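# Every unital classifiable C\*-algebra is the crossed product of a free minimal action on a one-dimensional continuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every unital, separable, simple, nuclear, $\mathcal Z$-stable C\*-algebra satisfying the UCT is the crossed product of a free minimal action of a countable group on a one-dimensional continuum. One locally solvable group suffices for all stably finite algebras, and one further group for all purely infinite algebras. This answers Problem XLV of Schafhauser, Tikuisis and White.

## 1. Introduction

Call a C\*-algebra *classifiable* if it is unital, separable, simple, nuclear, $\mathcal Z$-stable and satisfies the UCT. Problem XLV of [STW] asks which classifiable algebras have the form $C(X)\rtimes_rG$, with $X$ compact and $G$ a countable discrete group.

**Previous results.** The weaker question about groupoid models has been settled. Li [Li] constructed C\*-diagonals in all stably finite classifiable algebras, and Ivanov and Raad [IR] removed the twist. Evington and Sibbel [ES] gave untwisted principal groupoid models for all UCT Kirchberg algebras. For the Jiang–Su algebra $\mathcal Z$, the first groupoid model is due to Deeley, Putnam and Strung [DPS1]. Diagonals in $\mathcal Z$ with one-dimensional spectrum were found by Li [Li] and by Obermeyer and Winter [OW].

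Much less was known for group actions. Crossed product models exist for many particular families, such as those of [DPS2], and for stable UCT Kirchberg algebras if $X$ may be noncompact [Wu]. Recently Curda, Hua and Slutsky [CHS] used acyclic groups to realize $\mathcal Z$ and $\mathcal O_\infty$, both over infinite-dimensional spaces. This solved the problem for strongly self-absorbing algebras satisfying the UCT. We solve it in general.

**Theorem A.** *There are countable, torsion-free, acyclic groups $\Gamma$ and $\Lambda$, with $\Gamma$ locally solvable, such that the following holds. Let $B$ be a classifiable C\*-algebra. Put $G=\Gamma$ if $B$ has a tracial state, and $G=\Lambda\times\Gamma$ otherwise. Then there is a free, minimal, amenable action of $G$ on a compact connected metrizable space $X$ of covering dimension one such that*
$$B\cong C(X)\rtimes_rG.$$

Two groups are necessary, since a nuclear algebra $C(X)\rtimes_rG$ has a tracial state exactly when $G$ is amenable. The dimension cannot be lowered in general, since $\mathcal Z$ has no nontrivial projections. Freeness of the action gives the following consequence.

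**Corollary B.** *Every classifiable C\*-algebra has a C\*-diagonal with trivial twist and with connected one-dimensional spectrum.*

**Method.** If $G$ is torsion-free and acyclic and $X$ is a one-dimensional continuum, the K-theory of the crossed product is governed by $H_*(G;H^1(X))$. We start from an action on an acyclic space with the right invariant measures (§3). We encode $K_0(B)$ in a $G$-module (§4) and insert this module into $H^1$ by a torus extension, whose rotation numbers give the trace pairing (§7). This creates unwanted higher cohomology. Blow-ups remove it without changing the part of the homology that computes $K_0$ (§§5–6). Iterating the two operations adjusts $K_1$ (§8).

The acyclic base in Proposition 3.1(a) is essentially the model of $\mathcal Z$ from [CHS]. Perturbing cocycles by coboundaries, as in §7, is a method of Glasner and Weiss [GW].

## 2. Conventions and quoted results

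Groups that act are countable, and the spaces they act on are compact and metrizable. Put $\mathbb T=\mathbb R/\mathbb Z$ and $e(s)=\exp(2\pi is)$. We write $H^*(X)$ for integral Čech cohomology, so $H^1(X)=[X,\mathbb T]$. A space or group is *acyclic* if it has the integral cohomology, respectively homology, of a point.

Groups act on functions by $gf=f\circ g^{-1}$. For a $G$-module $V$ we write $V^G$ for the invariants and $V_G=V/IV$ for the coinvariants, where $I\subset\mathbb ZG$ is the augmentation ideal. Tensor products are over $\mathbb Z$, with the diagonal action. For group homology see [Br].

Put $A(X,G)=C(X)\rtimes_rG$, and let $\operatorname{Prob}_G(X)$ be the set of invariant probability measures. An action is amenable if and only if $A(X,G)$ is nuclear [BO]. A *system* $(X,G)$ is a free, minimal, amenable action of an infinite torsion-free group on a continuum.

An *extension* $(X',G')\to(X,G)$ consists of an inclusion $G\subset G'$ and a continuous $G$-equivariant surjection $X'\to X$. A sequence of extensions has a *limit* $(\varprojlim X_i,\bigcup G_i)$. Its crossed product and cohomology are the direct limits, and its space of invariant measures is the inverse limit. Freeness, minimality and amenability each pass to limits.

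We use the following standard results.

**(F1)** For a system, $A(X,G)$ is unital, separable, simple [AS] and nuclear, and satisfies the UCT [Tu]. Its tracial state space is $\operatorname{Prob}_G(X)$.

**(F2)** A classifiable algebra is determined by $K_0$, the class of the unit, $K_1$, the possibly empty trace simplex, and the pairing of traces with $K_0$. See [Ph], [CGSTW] and the references there.

**(F3)** For an amenable action of a torsion-free group there is a spectral sequence
$$E^2_{pq}=H_p(G;K_q(C(X)))\Longrightarrow K_{p+q}(A(X,G)),$$
natural for extensions. It comes from the skeleta of $BG$ and the Baum–Connes isomorphism [Ka], [Tu], [CEO]. For $G=\mathbb Z$ it is the Pimsner–Voiculescu sequence. For a one-dimensional continuum, $K^0(X)=\mathbb Z$ and $K^1(X)=H^1(X)$.

**(F4)** Let $t$ be a homeomorphism of $X$. Consider the group of pairs $(\theta,h)\in C(X,\mathbb T)\times C(X,\mathbb R)$ with $\theta\circ t-\theta=h$ mod $\mathbb Z$. Each pair defines the unitary $(x,s)\mapsto e(\theta(x)+sh(x))$ on the mapping torus. Connes' Thom isomorphism turns it into a class $b(\theta,h)\in K_0(C(X)\rtimes_t\mathbb Z)$.

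The map $b$ is additive and equivariant for homeomorphisms commuting with $t$. With the sign chosen so that $b(0,1)=[1]$, the trace given by an invariant measure $\nu$ takes the value $\int h\,d\nu$ on $b(\theta,h)$. The Pimsner–Voiculescu boundary of $b(\theta,h)$ is $\pm[\theta]$, with a universal sign. See [Co], [Ex].

**(F5)** Consider a probability-preserving action of an infinite amenable group, a finite partition $\mathcal P$, and an invariant $\sigma$-algebra $\mathcal A$. Entropy satisfies
$$h(\mathcal P|\mathcal A)=\inf_F\frac{H(\mathcal P^F|\mathcal A)}{|F|},\qquad h(\mathcal P)\le h(\mathcal A)+h(\mathcal P|\mathcal A),$$
where $F$ runs over all nonempty finite subsets of the group. Partitions of entropy zero generate a factor of entropy zero. See [DFR], [KL].

In particular, a finite-alphabet Bernoulli factor is independent of every zero-entropy factor $\mathcal A$. Indeed, its generator satisfies $H(\mathcal P^F|\mathcal A)\ge|F|H(\mathcal P)$ for all $F$.

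**(F6)** Every free probability-preserving action of an infinite group weakly contains the Bernoulli actions [AW].

## 3. Base systems

**Proposition 3.1.**

(a) *There is a system $(Z,\Gamma)$ with $Z$ and $\Gamma$ acyclic, $\Gamma$ locally solvable, and $\Gamma\cong\bigoplus_{\mathbb N}\Gamma$. It has a unique invariant measure $\mu$, which has entropy zero, and $A(Z,\Gamma)$ contains $\mathcal Z$ unitally.*

(b) *For every nonempty metrizable Choquet simplex $\Delta$ there is a system $(X,\Gamma)$ with $X$ acyclic and $\operatorname{Prob}_\Gamma(X)\cong\Delta$.*

(c) *There is a system $(Y,\Lambda)$ with $Y$ and $\Lambda$ acyclic such that the constant function $1$ has class zero in $C(Y,\mathbb R)_\Lambda$.*

*Proof.* By [DPS1] there is a minimal, uniquely ergodic homeomorphism $\zeta$ of an infinite acyclic continuum $D$ whose crossed product contains $\mathcal Z$ unitally.

*Making the group acyclic.* Let $(Y,H)$ be a system with $Y$ acyclic. Let $H^\sharp\subset H^{\mathbb Z}$ consist of the sequences that are trivial for $i\ll0$ and constant for $i\gg0$. Put $H'=H^\sharp\rtimes\langle\sigma\rangle$, where $\sigma$ is the left shift. This group acts on $Y'=Y^{\mathbb Z}\times D$: the subgroup $H^\sharp$ acts coordinatewise on $Y^{\mathbb Z}$, and $\sigma$ acts by the shift times $\zeta$.

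The group $H'$ is torsion-free, the space $Y'$ is acyclic, and the action is free. Since $H^\sharp\supset\bigoplus_{\mathbb Z}H$, the action is minimal, and it is uniquely ergodic if $(Y,H)$ is. The group $H^\sharp$ is an increasing union of groups $H^{2k+1}$, each acting amenably on a factor $Y^{2k+1}$. Hence $A(Y',H')=A(Y',H^\sharp)\rtimes\mathbb Z$ is nuclear. The coordinate $0$ makes $(Y',H')$ an extension of $(Y,H)$.

Iterate and take the limit. For $g\in H$, let $\phi(g)\in H'$ have entry $g$ for $i\ge1$ and $1$ elsewhere. Then $\phi$ is a homomorphism and $g=\sigma\phi(g)\sigma^{-1}\phi(g)^{-1}$. So the limit group is binate, and binate groups are acyclic [Be], [Va].

(a) Apply this procedure to $(D,\mathbb Z)$ to obtain $(Z_0,\Gamma_0)$. The groups at the finite stages are solvable. Put $Z=Z_0^{\mathbb N}$ and $\Gamma=\bigoplus_{\mathbb N}\Gamma_0$. A partition depending on finitely many coordinates is fixed by an infinite subgroup, so it has entropy zero by (F5). The other assertions follow from the construction.

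The measure $\mu$ has full support and no atoms. A generic continuous real function on $Z$ therefore has an atomless law. Composing it with its distribution function, we obtain a continuous map
$$\eta:Z\to[0,1]\quad\text{with uniform law},$$
which we fix from now on.

(b) The simplex $\Delta$ is the trace simplex of a simple unital AF algebra [Bl]. So $\Delta=\varprojlim(\Delta_n,a_n)$, where the $\Delta_n$ are finite-dimensional simplices and the affine map $a_n$ sends $\Delta_{n+1}$ into the interior of $\Delta_n$.

Choose a partition of unity on $[0,1]$, indexed by the vertices of $\Delta_n$, in which each function equals $1$ on some interval. Integration gives an affine map $\epsilon_n:\operatorname{Prob}[0,1]\to\Delta_n$. Every interior point of $\Delta_n$ is the image of a measure with a continuous, strictly positive density. Choosing such measures for the vertices of $\Delta_{n+1}$ gives an affine map $\kappa_n:\Delta_{n+1}\to\operatorname{Prob}[0,1]$ with $\epsilon_n\kappa_n=a_n$.

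Let $q_n(s,\cdot)$ be the quantile function of $\kappa_n\epsilon_{n+1}(\delta_s)$. It is jointly continuous. Let $\Gamma^n$ act on $Z^n\times[0,1]$, trivially on the interval, and take the limit $X$ along
$$(z_1,\dots,z_{n+1},s)\longmapsto\big(z_1,\dots,z_n,q_n(s,\eta(z_{n+1}))\big).$$
This is a free action of $\bigoplus\Gamma\cong\Gamma$ on an acyclic continuum.

The invariant measures at stage $n$ are the products $\mu^n\times\nu$, and the connecting maps act on $\nu$ by $\kappa_n\epsilon_{n+1}$. Hence $\operatorname{Prob}_\Gamma(X)\cong\Delta$. Every invariant measure on $X$ has full support, because its image at each stage does. As $\Gamma$ is amenable, the action is minimal.

(c) By Bers [Bers] there is a Kleinian group $H$, isomorphic to a closed orientable hyperbolic surface group, whose domain of discontinuity is nonempty, connected and simply connected. Its limit set $Y\subset S^2$ is acyclic by Alexander duality. The action on $Y$ is minimal. It is amenable, since $H$ is discrete in $PSL_2(\mathbb C)$ and $S^2$ is the quotient of $PSL_2(\mathbb C)$ by a closed amenable subgroup [BO, §5.4].

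Ping-pong gives $a,b\in H$ and an open set $O\subset Y$ such that $aO$ and $bO$ are disjoint subsets of $O$ and $a^{-1}O\cup b^{-1}O=Y$. By a partition of unity, $1$ is congruent modulo $I\,C(Y,\mathbb R)$ to some $f\in C_0(O)$. The operator $T=(a+b)/2$ has norm at most $1/2$ on $C_0(O)$. So $f=(1-T)\sum_{n\ge0}T^nf$ lies in $I\,C(Y,\mathbb R)$. Thus $[1]=0$, and this persists in all extensions.

We next make the action free. For $g\ne1$ put
$$D_g=\{\xi:H\to D\mid \xi(gk)=\zeta\xi(k)\text{ for all }k\}\cong D^{\langle g\rangle\backslash H}.$$
The group $H$ acts by right translation, and $g$ has no fixed point. The group $V_g=\mathbb Z[\langle g\rangle\backslash H]$ acts minimally on $D_g$ by coordinatewise powers of $\zeta$. So the torsion-free group $(\bigoplus_gV_g)\rtimes H$ acts minimally on the acyclic space $Y\times\prod_gD_g$. This action is amenable, because its action on $Y$ has an abelian normal subgroup acting trivially and the quotient $H$ acts amenably.

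Iterating this step gives a free action in the limit. Finally, make the group acyclic as above. ∎

**Standing notation.** Fix $G_0\in\{\Gamma,\Lambda\times\Gamma\}$ and a subgroup $E\cong\mathbb Z^2$ of $G_0$. From now on, the group $G$ of a system is $G_0$ times a finite or countable direct sum of copies of $\Gamma$. Any such $G$ is isomorphic to $G_0$, torsion-free and acyclic. In particular $I=I^2$. Every finite subset of $G$ is centralized by some nontrivial element.

Call a module *loose* if it is free abelian and has no nonzero $E$-fixed vector.

## 4. Modules with prescribed homology

A *filtration* always means an exhaustive increasing chain $0=V_0\subset V_1\subset\cdots$. Call a countable $G$-module $P$ *tame* if:

* **(T1)** $P$ embeds in a free $\mathbb ZG$-module;
* **(T2)** $P$ has a filtration whose quotients are direct sums of modules $\mathbb Z[G/L]$ with $L$ cyclic or trivial;
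* **(T3)** $H_1(G;P\otimes V)=0$ whenever $V^E=0$.

Countable free modules are tame, and tame modules are loose. By (T2), $H_j(G;P\otimes V)=0$ for all $j\ge2$ and all $V$.

Call a finite set $S\subset G\setminus\{1\}$ *good* if $\langle S\rangle\supset E$ and some $s\in S$ commutes with all of $S$. Every finite subset of $G\setminus\{1\}$ lies in a good set. Let $N_S$ be the module with generators $p_g$ $(g\in S)$ and the single relation $\sum_g(g-1)p_g=0$.

**Lemma 4.1.** *If $S$ is good, then $N_S$ is tame and embeds in a finite direct sum of copies of $I$.*

*Proof.* Right multiplication by $s-1$ on $\mathbb ZG$ is injective. So the $p_g$ with $g\ne s$ freely generate a submodule, with quotient $\mathbb Z[G/\langle s\rangle]$. This gives (T2). Tensoring the resolution $0\to\mathbb ZG\to\mathbb ZG^S\to N_S\to0$ with $V$ gives $H_1(G;N_S\otimes V)\cong V^{\langle S\rangle}$. This gives (T3).

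Define a module map $N_S\to I^{S\setminus\{s\}}$ by
$$\sum_gy_gp_g\longmapsto\big(y_g(s-1)-y_s(g-1)\big)_{g\ne s}.$$
It is well defined because $s$ commutes with $S$. Suppose an element maps to zero. Then the image of $y_s$ in $\mathbb Z[G/\langle s\rangle]$ is invariant under the right action of $\langle S\rangle/\langle s\rangle$. This group is infinite and acts freely on $G/\langle s\rangle$, so the image is zero. Hence $y_s=w(s-1)$ for some $w$. Cancelling $s-1$ gives $y_g=w(g-1)$ for all $g$, so the element is zero in $N_S$. ∎

**Lemma 4.2.** *Let $K$ be a countable abelian group and $u\in K$. Let $V$ be a $G$-module, $v\in V^G$, and $\lambda:K\to V_G$ a homomorphism with $\lambda(u)=[v]$. Then there are an exact sequence of $G$-modules*
$$0\to\mathbb Z\mathbf 1\to\tilde P\to P\to0,$$
*with $\mathbf 1$ fixed by $G$ and $P$ tame, and a $G$-map $h:\tilde P\to V$, such that:*

1. *$H_j(G;\tilde P)=0$ for $j\ge1$, and $(\tilde P_G,[\mathbf 1])\cong(K,u)$;*
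2. *$h(\mathbf 1)=v$, and $h$ induces $\lambda$ on coinvariants.*

*Consequently $P_G=K/\mathbb Zu$, $H_1(G;P)\cong\ker(\mathbb Z\xrightarrow{u}K)$, and $H_j(G;P)=0$ for $j\ge2$. Moreover:*

3. *If $u$ has finite order $n$, there are a good set $S$ and elements $p_g\in\tilde P$ with $\sum_{g\in S}(g-1)p_g=n\mathbf 1$. Their images generate a copy of $N_S$ in $P$, and $H_1(G;N_S)\to H_1(G;P)$ is onto.*

*Proof.* We construct an increasing sequence of modules $\tilde P_i$ with $H_j(G;\tilde P_i)=0$ for $j\ge1$. They will carry compatible maps:

* a surjection $\pi:(\tilde P_i)_G\to K$ with free abelian kernel;
* a $G$-map $h:\tilde P_i\to V$ inducing $\lambda\pi$;
* a $G$-map $\iota:\tilde P_i\to J_i$ with kernel $\mathbb Z\mathbf 1$, where $J_i$ is a direct sum of copies of $I$.

Start with $\tilde P_0=\mathbb Z\mathbf 1\oplus\bigoplus_{k\in K}\mathbb ZG\,e_k$. Put $\pi(\mathbf 1)=u$, $\pi(e_k)=k$ and $h(\mathbf 1)=v$, and let $h(e_k)$ lift $\lambda(k)$. For a fixed $g\neq1$, let $\iota(e_k)$ be $g-1$ in the $k$-th summand, and put $\iota(\mathbf 1)=0$.

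Given $\tilde P_i$, lift a basis of $\ker\pi$ to elements $r\in\tilde P_i$. Put $W=V\oplus J_i$. Since $(J_i)_G=0$, each $(h(r),\iota(r))$ lies in $IW=I^2W$. So
$$(h(r),\iota(r))=\sum_{g\in S_r}(g-1)w_{r,g},\qquad w_{r,g}\in IW.$$
By adding zero terms we may assume that $S_r$ is good. Form $\tilde P_{i+1}$ by adjoining generators $p_{r,g}$ subject to the relations
$$r=\sum_{g\in S_r}(g-1)p_{r,g}.$$

Let $F$ be the free module on the new generators. The relations freely generate a submodule $F'\subset\tilde P_i\oplus F$, which projects injectively to $F$. Hence $\tilde P_i$ embeds in $\tilde P_{i+1}$, with quotient $\bigoplus_rN_{S_r}$. On coinvariants, $F'_G$ maps isomorphically onto $\ker\pi$. So $\tilde P_{i+1}$ has no higher homology, and $(\tilde P_{i+1})_G=K\oplus F_G$.

Extend $\pi$ by zero on $F_G$, and extend $(h,\iota)$ by $p_{r,g}\mapsto w_{r,g}$. As $w_{r,g}\in IW$, the map $h$ still induces $\lambda\pi$. Finally, add new components to $\iota$, given by the quotient map to $\bigoplus_rN_{S_r}$ followed by the embeddings of Lemma 4.1. The kernel of $\iota$ is then $\mathbb Z\mathbf 1$ again.

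Put $\tilde P=\bigcup\tilde P_i$. Each $\ker\pi$ dies at the next stage, so (1) and (2) hold. The map $\iota$ gives (T1) for $P$. Properties (T2) and (T3) follow from the filtration and Lemma 4.1. The homology of $P$ follows from the long exact sequence and acyclicity of $G$.

For (3), note that $n\mathbf 1$ generates a direct summand of the first $\ker\pi$, because the quotient embeds in $\bigoplus\mathbb Ze_k$. So we can take $r=n\mathbf 1$ as one of the first relations. Its generators span a direct summand $N_S$ of $\tilde P_1/\mathbb Z\mathbf 1$. The connecting map $H_1(G;N_S)\to\mathbb Z$ has image $n\mathbb Z$. The connecting map $H_1(G;P)\to\mathbb Z$ is injective with the same image. ∎

## 5. Homological bookkeeping

Let $C$ be a cochain complex of $G$-modules in nonnegative degrees. Let $\mathbb H_k(G;C)$, $k\in\mathbb Z$, be its hyperhomology, computed from the bar resolution with the direct sum total complex. A module $V$ placed in degree $q$ has $\mathbb H_k=H_{k+q}(G;V)$. Hyperhomology respects quasi-isomorphisms and direct limits, and has the usual long exact sequences.

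Call $C$ *negligible* if $\mathbb H_k(G;C)=0$ for all $k\ge0$. Call it *strongly negligible* if in addition $\mathbb H_{-1}(G;C)$ is free abelian.

**Lemma 5.1.** *If the quotients of a filtration of $C$ are negligible, or strongly negligible, then so is $C$. In particular this holds if every $H^q(C)$, placed in degree $q$, has the property.*

*Proof.* Use long exact sequences and pass to the limit. In the strong case, the maps $\mathbb H_{-1}(C_i)\to\mathbb H_{-1}(C_{i+1})$ are injective, and their cokernels are subgroups of free abelian groups. So the limit is free. For the last statement use the truncations $\tau_{\le q}C$. ∎

For a continuum $X$, let $C^\bullet(X)$ be the global sections of the Godement resolution of the constant sheaf $\mathbb Z$. This complex is functorial and computes $H^*(X)$. Define
$$\mathbb H_k(X,G)=\mathbb H_k(G;C^\bullet(X)/\mathbb Z).$$
These groups commute with limits of extensions, by continuity of Čech cohomology. They do not change on passing to $(X\times Z,G\times\Gamma)$, since $Z$ and $\Gamma$ are acyclic. The triangle $H^1(X)[-1]\to C^\bullet(X)/\mathbb Z\to\tau_{\ge2}C^\bullet(X)$ gives natural maps
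$$H_{k+1}(G;H^1(X))\longrightarrow\mathbb H_k(X,G).\tag{5.1}$$
They are isomorphisms if $H^q(X)=0$ for all $q\ge2$.

Call an extension of systems $(X',G')\to(X,G)$ *clean* if:

* **(C1)** $\operatorname{Prob}_{G'}(X')\to\operatorname{Prob}_G(X)$ is bijective;
* **(C2)** $H^1(X)\to H^1(X')$ is injective with loose cokernel;
* **(C3)** $\mathbb H_k(X,G)\to\mathbb H_k(X',G')$ is bijective for all $k\ge0$.

Compositions and limits of clean extensions are clean. The extension $(X\times Z,G\times\Gamma)$ is clean, its invariant measures being the products $\nu\times\mu$. By (C2), clean extensions preserve looseness of $H^1$.

## 6. Reducing the dimension

**Lemma 6.1.** *Let $(X,G)$ be a system. Let $\Sigma\subset X$ be closed, nowhere dense, and null for all invariant measures. Let $O\supset\Sigma$ be open and $w_0:X\setminus\Sigma\to\mathbb T$ continuous. Then there is a continuous $w:X\setminus\Sigma\to\mathbb T$, equal to $w_0$ outside $O$, such that*
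$$X'=\{(x,\theta)\in X\times\mathbb T^G\mid\theta(g)=w(gx)\text{ whenever }gx\notin\Sigma\},$$
*with the action $g(x,\theta)=(gx,\theta(\,\cdot\,g))$, is a clean extension of $(X,G)$. There is an exact sequence*
$$0\to\mathbb H_{-1}(X,G)\to\mathbb H_{-1}(X',G)\to C(\Sigma,\mathbb Z)\to\mathbb H_{-2}(X,G).$$

*Proof.* For a nonempty finite $F\subset G$ put $\Sigma_F=\bigcap_{g\in F}g^{-1}\Sigma$. Fix a countable basis of $X$. Enumerate the triples $(F_i,O_i,\theta_i)$ in which $O_i$ is a basic open set meeting $\Sigma_{F_i}$ and $\theta_i\in(\mathbb Q/\mathbb Z)^{F_i}$.

The set $X\setminus G\Sigma$ is comeagre, and orbits are meagre. So we can choose points $y_i\in O_i\setminus G\Sigma$ in distinct orbits such that $F_iy_i$ lies in $O$ and within distance $1/i$ of $\Sigma$. By freeness the points $gy_i$ $(g\in F_i)$ are distinct. They form a closed discrete subset of $X\setminus\Sigma$. By Tietze's theorem we can add to $w_0$ a real function vanishing outside $O$ so that the sum $w$ satisfies $w(gy_i)=\theta_i(g)$.

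The projection $\pi:X'\to X$ has tori as fibres, so $X'$ is a continuum. The fibres over $X\setminus G\Sigma$ are single points, which gives (C1).

These single points are dense in $X'$. To approximate $(x,\theta)$ in finitely many coordinates $g$, use the points $y_i$ for the coordinates with $gx\in\Sigma$, and continuity of $w$ for the others. A nonempty closed invariant subset of $X'$ maps onto $X$, so it contains all one-point fibres. Hence $X'$ is minimal, and $(X',G)$ is a system.

By proper base change, the stalk of $R^q\pi_*\mathbb Z$ at $x$ is $H^q(\mathbb T^{\{g:gx\in\Sigma\}})$. Thus $\pi_*\mathbb Z=\mathbb Z$. For $q\ge1$, cup products of the coordinate classes identify $R^q\pi_*\mathbb Z$ with the direct sum, over $|F|=q$, of the constant sheaves on the closed sets $\Sigma_F$. Therefore
$$H^p(X;R^q\pi_*\mathbb Z)=\bigoplus_{|F|=q}H^p(\Sigma_F).$$
A torsion-free group acts freely on its nonempty finite subsets. So these modules are induced from the trivial group and have no higher homology.

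The Leray filtration of the cone of $C^\bullet(X)\to C^\bullet(X')$ is $G$-equivariant. Its $q$-th quotient, $q\ge1$, has the displayed module as its cohomology in degree $p+q$. Only $(p,q)=(0,1)$ contributes to $\mathbb H_k$ for $k\ge-1$. So the cone is negligible and its $\mathbb H_{-1}$ is $C(\Sigma,\mathbb Z)$. This proves (C3) and the exact sequence.

Finally, $C(\Sigma,\mathbb Z)$ is free abelian, and the Leray sequence
$$0\to H^1(X)\to H^1(X')\to\mathbb ZG\otimes C(\Sigma,\mathbb Z)$$
gives (C2). ∎

**Proposition 6.2.** *Every system $(X,G)$ has a clean extension $(X',G')$ with $\dim X'=1$ such that $\mathbb H_{-1}(X,G)\to\mathbb H_{-1}(X',G')$ is injective with free abelian cokernel.*

*Proof.* Let $f\in C(X,\mathbb C)$ and $\varepsilon>0$. On the system $(X\times Z,G\times\Gamma)$ put $f_1(x,z)=f(x)+\varepsilon\eta(z)$. The zero set $\Sigma$ of $f_1$ meets each $\{x\}\times Z$ in a $\mu$-null set. So $\Sigma$ is nowhere dense and null for all invariant measures.

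Apply Lemma 6.1 with $e(w_0)=f_1/|f_1|$ and $O=\{|f_1|<\varepsilon\}$. On the new space, the function $(|f_1|+\varepsilon)\,e(\theta(1))$ is invertible and within $4\varepsilon$ of $f$. The extension is clean, and on $\mathbb H_{-1}$ it is injective with free cokernel.

Repeat this countably often. By a diagonal enumeration, treat a dense sequence of functions from every stage, each with arbitrarily small $\varepsilon$. In the limit $X'$, the invertible elements are dense in $C(X',\mathbb C)$, which means $\dim X'\le1$. An infinite continuum has dimension at least one. ∎

## 7. Torus extensions

Let $(X,G)$ be a system, $P$ a tame module, and $\alpha:P\to C(X,\mathbb T)$ a $G$-map. Put $G'=G\times\Gamma$, fix $t\in\Gamma\setminus\{1\}$, and write $y=(x,z)\in X\times Z$. The dual $\hat P=\operatorname{Hom}(P,\mathbb T)$ is a torus with a $G$-action.

Given continuous $G$-equivariant maps $c_m:X\times Z\to\hat P$ for $m\ge0$, let $X'$ be the space of all $(y,(\theta_m)_{m\ge0})$, with $\theta_m:\Gamma\to\hat P$, such that
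$$\theta_m(t\gamma)=\theta_m(\gamma)+\theta_{m-1}(\gamma)+c_m(\gamma y)\qquad(\gamma\in\Gamma,\ m\geq 0).\tag{7.1}$$
Here $\theta_{-1}=0$. Let $G$ act diagonally, and let $\gamma(y,\theta)=(\gamma y,\theta(\,\cdot\,\gamma))$. If $\mathcal T\ni1$ is a transversal for $\langle t\rangle\backslash\Gamma$, then
$$X'\cong X\times Z\times\hat P^{\,\mathbb N_0\times\mathcal T}.\tag{7.2}$$
So $G'$ acts freely and amenably on the continuum $X'$.

We use maps $c_m$ of the following form. Fix an embedding $(\iota_k)_k:P\to\bigoplus_{k\in\mathbb N}\mathbb ZG$. Let $\mathfrak F$ be the Fréchet space, with the product topology, of families $f=(f_{m,k})$ in $C(X\times Z,\mathbb R)$ satisfying $\int f_{m,k}(x,z)\,d\mu(z)=0$ for all $x$. Put
$$\beta_m(p)=\sum_k\iota_k(p)f_{m,k},\qquad c_0(y)(p)=\alpha(p)(x)+\beta_0(p)(y),\qquad c_m(y)(p)=\beta_m(p)(y)\ \ (m\ge1),$$
where the values of $c_m$ are read mod $\mathbb Z$. Denote the resulting space by $X'_f$.

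**Lemma 7.1.** *For generic $f\in\mathfrak F$, the action of $G'$ on $X'_f$ is minimal and (C1) holds.*

*Proof.* Fix a nontrivial character $\chi$ of the torus in (7.2), a function $\psi\in C(Z)$ with $\|\psi\|\le1$, and $\varepsilon>0$. Let $\mathfrak U$ be the set of $f$ such that
$$\Big|\int\psi\chi\,d\nu\Big|<\varepsilon\quad\text{for all }\nu\in\operatorname{Prob}_\Gamma(X'_f).$$
All the $X'_f$ lie in one compact $\Gamma$-space, and (7.1) is a closed condition jointly in $f$ and the point. Taking weak\* limits of measures shows that $\mathfrak U$ is open. We show that it is dense.

Fix $f$. Let $m$ be the largest level on which $\chi$ depends. Its factor at that level is $e\big(\sum_{\gamma\in\mathcal T_0}\theta_m(\gamma)(p_\gamma)\big)$, with $\mathcal T_0\subset\mathcal T$ finite and nonempty and all $p_\gamma\ne0$. Let $W_f$ be the factor of $X'_f$ that forgets the levels above $m$.

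*Step 1: every $\Gamma$-invariant measure on $W_f$ has entropy zero.* The factor $X\times Z$ has entropy zero, since $\Gamma$ fixes $X$. Let $\mathcal P$ be a finite partition depending on $(y,\theta_0(1),\dots,\theta_m(1))$. By (7.1), $t$ acts on these coordinates by an iterated skew product with compact group translations. So $\mathcal P$ has $t$-entropy zero relative to $X\times Z$. Taking $F=\{1,t,\dots,t^l\}$ in (F5) shows that its relative $\Gamma$-entropy is zero too. These partitions generate under $\Gamma$, so the claim follows from (F5).

*Step 2: the perturbation.* Choose $\gamma_0\in\mathcal T_0$ and $k$ with $\iota_k(p_{\gamma_0})\ne0$. Let $v_1,\dots,v_d$ be a partition of unity on $X$, and put $\lambda_{\gamma,j}=\iota_k(p_\gamma)v_j\in C(X,\mathbb R)$. By freeness we can take the supports so small that, for every $x$, each contains at most one point $g^{-1}x$ with $g$ in the support of $\iota_k(p_{\gamma_0})$. Then for every $x$ some $\lambda_{\gamma_0,j}(x)$ is nonzero.

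Let $\delta>0$ be arbitrarily small, with $2\pi\delta\|\lambda_{\gamma,j}\|\le1$ for all $\gamma,j$. By compactness there is an integer $L$ such that
$$\sup_x\prod_{\gamma,j}\cos\big(2\pi\delta\lambda_{\gamma,j}(x)\big)^L<\varepsilon.\tag{7.3}$$
For a continuous $w=(w_j):Z\to[-1,1]^d$ put
$$\varphi(x,z)=\delta\sum_jv_j(x)\sum_{l=0}^{L-1}w_j(t^lz).$$
Let $f'\in\mathfrak F$ be obtained by adding $\varphi\circ t-\varphi$ to $f_{m,k}$. This change has norm at most $2\delta$.

Adding $(\iota_k(p)\varphi)(\gamma y)$ to $\theta_m(\gamma)(p)$ defines a $\Gamma$-isomorphism $W_f\to W_{f'}$. So $f'\in\mathfrak U$ provided that, for all $\nu\in\operatorname{Prob}_\Gamma(W_f)$,
$$\Big|\int\psi\chi\cdot e\Big(\delta\sum_{\gamma\in\mathcal T_0}\sum_j\sum_{l<L}\lambda_{\gamma,j}(x)\,w_j(t^l\gamma z)\Big)\,d\nu\Big|<\varepsilon.\tag{7.4}$$

*Step 3: the choice of $w$.* Let $\mathbb P$ be the law of independent uniform signs on $\Omega=([-1,1]^d)^\Gamma$. By (F6) and Lusin's theorem there are continuous maps $w^{(i)}$ such that the law of $(w^{(i)}(\gamma z))_\gamma$ under $\mu$ tends to $\mathbb P$.

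Suppose (7.4) fails for every $w^{(i)}$, with a measure $\nu_i$. Each $\nu_i$ has $Z$-marginal $\mu$. Hence the joint laws on $W_f\times\Omega$ accumulate at an invariant measure with $\Omega$-marginal $\mathbb P$. By Step 1 and (F5), this measure is a product. The elements $t^l\gamma$ are distinct, so integrating over $\Omega$ gives the product of cosines in (7.3). The limiting integral therefore has modulus less than $\varepsilon$, a contradiction. Thus $\mathfrak U$ is dense.

*Conclusion.* By Baire's theorem, a generic $f$ satisfies $\int\psi\chi\,d\nu=0$ for all $\psi$, all nontrivial $\chi$, and all $\Gamma$-invariant $\nu$. For every $x\in X$, the only $\Gamma$-invariant measure on the fibre of $X'_f$ over $x$ is then $\mu\times\mathrm{Haar}$.

This measure has full support, so $\Gamma$ acts minimally on each fibre. As $G$ acts minimally on $X$, the $G'$-action is minimal. By disintegration, every probability measure on $X$ has a unique $\Gamma$-invariant lift. By uniqueness, the lift of a $G$-invariant measure is $G$-invariant. This is (C1). ∎

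Fix such an $f$ and write $X'=X'_f$.

**Lemma 7.2.** *Suppose that $H^1(X)$ is loose and $H^q(X)=0$ for $q\ge2$.*

(a) *There is an exact sequence of $G'$-modules $0\to H^1(X)\to H^1(X')\to Q\to0$, with $Q$ loose and*
$$H_j(G';Q)\cong H_{j-1}(G;P),$$
*naturally in $P$. The connecting map $P_G=H_1(G';Q)\to H^1(X)_G$ is induced by $\pm\alpha$.*

(b) *The complex $\tau_{\ge2}C^\bullet(X')$ is negligible, and strongly negligible if $P$ is a free module. Hence for $(X',G')$ the map (5.1) is bijective for $k\ge0$ and injective for $k=-1$. In the latter case its cokernel is free abelian if $P$ is a free module.*

*Proof.* (a) Let $U=\bigoplus_{m\ge0}\mathbb Zu_m$, with trivial $G$-action and $t^{-1}u_m=u_m+u_{m-1}$, where $u_{-1}=0$. By (7.1) and (7.2),
$$Q=\operatorname{Ind}_{G\times\langle t\rangle}^{G'}(P\otimes U),$$
with $p\otimes u_m$ represented by the function $\theta_m(1)(p)$. As a $G$-module, $Q$ is a direct sum of copies of $P$, so it is loose.

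The map $t^{-1}-1$ on $U$ is onto, with kernel $\mathbb Zu_0$. Shapiro's lemma and the Hochschild–Serre sequence now give the homology. The class $[p]\in P_G$ corresponds to the image of $p\otimes u_0\in Q^{\langle t\rangle}=H_1(\langle t\rangle;Q)$. The connecting map for $\langle t\rangle$ sends this element to
$$\pm[\theta_0(t)(p)-\theta_0(1)(p)]=\pm[\alpha(p)].$$
The assertion follows by naturality.

(b) By the Künneth formula there are exact sequences of $G'$-modules
$$0\to H^1(X)\otimes\textstyle\bigwedge^{q-1}Q\to H^q(X')\to\bigwedge^qQ\to0.\tag{7.5}$$
By (T2), $Q$ has a filtration whose quotients are sums of permutation modules $\mathbb Z[G'/(L\times\langle t\rangle)]$ with $L$ cyclic or trivial. So for $k\ge1$ the module $\bigwedge^kQ$ has a filtration whose quotients are sums of modules induced from sign characters. The subgroups involved are stabilizers of $k$-element sets of cosets. They are torsion-free and virtually embed in $\mathbb Z^2$, so they have cohomological dimension at most two by Serre's theorem. Hence
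$$H_j\big(G';V\otimes\textstyle\bigwedge^kQ\big)=0\qquad(j\ge3,\ k\ge1,\ V\text{ arbitrary}).\tag{7.6}$$

If $V^E=0$, then $H_j(G;P\otimes U\otimes V)=0$ for $j\ge1$, by tameness. Shapiro's lemma and the Hochschild–Serre sequence give $H_2(G';Q\otimes V)=0$. This applies to $V=H^1(X)$ and to $V=Q$.

Multiplication by $2$ on $\bigwedge^2Q$ factors through $Q\otimes Q$, so it is zero on $H_2(G';\bigwedge^2Q)$. It is also injective there, by (7.6) with $V=\mathbb Z/2$. Thus $H_2(G';\bigwedge^2Q)=0$.

With (7.5), we obtain $H_j(G';H^q(X'))=0$ whenever $j\ge q\ge2$. Lemma 5.1 gives negligibility.

If $P$ is free, the stabilizers above are cyclic or trivial. For $q\ge2$, both outer terms of (7.5) are then filtered by sums of modules induced from free abelian modules over such groups. These modules have free abelian $H_1$ and no higher homology. So they are strongly negligible in any degree $q\ge2$, and Lemma 5.1 applies again. ∎

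**Proposition 7.3.** *Let $(X,G)$ be a one-dimensional system with $H^1(X)$ loose, and let $J\subset\mathbb H_{-1}(X,G)$ be a subgroup. There is a one-dimensional clean extension for which the induced map on $\mathbb H_{-1}$ has kernel $J$. If $J$ is free abelian, the cokernel can be taken free abelian. The extension factors through $(X\times Z,G\times\Gamma)$.*

*Proof.* We have $\mathbb H_{-1}(X,G)=H^1(X)_G$. The kernel of the surjection $C(X,\mathbb T)_G\to H^1(X)_G$ is a quotient of $C(X,\mathbb R)$, hence divisible. So the inclusion of $J$ lifts to a homomorphism $J\to C(X,\mathbb T)_G$.

Apply Lemma 4.2 with $K=\mathbb Z\oplus J$, $u=(1,0)$, $V=C(X,\mathbb T)$ and $v=0$. We get a tame module $P$ with $P_G=J$ and no higher homology, and a map $\alpha:P\to C(X,\mathbb T)$ inducing the inclusion $J\subset H^1(X)_G$. If $J$ is free, take instead the free module on a basis of $J$, with $\alpha$ given by lifts of the basis.

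Form the torus extension $(X',G')$. Then $H_*(G';Q)$ is $J$, concentrated in degree one, and the connecting map is the inclusion up to sign. So $H_j(G;H^1(X))\to H_j(G';H^1(X'))$ is bijective for $j\ge1$, and onto with kernel $J$ for $j=0$. By Lemmas 7.1 and 7.2 the extension is clean and has the required effect on $\mathbb H_{-1}$. Follow it by the extension of Proposition 6.2. ∎

## 8. Proof of Theorem A

Let $B$ be classifiable, and put $K=K_0(B)$ and $u=[1_B]$. Define $n\ge0$ by $n\mathbb Z=\ker(\mathbb Z\xrightarrow{u}K)$.

### Step 1. The base

Suppose $T(B)\ne\emptyset$. Put $G_0=\Gamma$ and take $(X_0,G_0)$ from Proposition 3.1(b), with $\operatorname{Prob}_{G_0}(X_0)=T(B)$. Integration defines a surjection $C(X_0,\mathbb R)_{G_0}\to\operatorname{Aff}T(B)$. Indeed, every continuous affine function on the traces of $A(X_0,G_0)$ is represented by a self-adjoint element, and hence by its conditional expectation.

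Choose a linear section sending $1$ to $[1]$. Composing it with the pairing $K\to\operatorname{Aff}T(B)$ gives
$$\lambda:K\to C(X_0,\mathbb R)_{G_0},\qquad\lambda(u)=[1].$$

If $T(B)=\emptyset$, put $(X_0,G_0)=(Y\times Z,\Lambda\times\Gamma)$ and $\lambda=0$. By Proposition 3.1(c) we again have $\lambda(u)=[1]$, and there is no invariant measure. In both cases $X_0$ is acyclic.

### Step 2. Inserting $K_0$

Apply Lemma 4.2 with $V=C(X_0,\mathbb R)$ and $v=1$, to get $\tilde P$, $P$ and $h$. Since $h(\mathbf 1)=1$, reduction mod $\mathbb Z$ gives $\alpha:P\to C(X_0,\mathbb T)$. Let $(X_1,G_1)$ be the corresponding torus extension. We keep the notation $t$, $\theta_m$, $\beta_m$, $Q$ for this particular extension.

We have $H^1(X_1)=Q$. By Lemma 7.2, for $k\ge0$,
$$\mathbb H_k(X_1,G_1)=H_{k+1}(G_1;Q)=H_k(G_0;P).$$

### Step 3. Adjusting $K_1$

All further extensions are clean. First apply Proposition 6.2. Then apply Proposition 7.3 infinitely often, each time killing all of $\mathbb H_{-1}$. The limit is one-dimensional and has $\mathbb H_{-1}=0$. It also has $\mathbb H_{-2}=0$, by (5.1).

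Next apply Lemma 6.1 with $w_0=0$ and with $\Sigma$ a countably infinite closed set. Such a set is nowhere dense, and it is null because invariant measures have no atoms. After another application of Proposition 6.2, the system is one-dimensional and $\mathbb H_{-1}$ is free abelian of infinite rank.

Choose a surjection from this group onto $K_1(B)$. Its kernel is free. Killing the kernel by Proposition 7.3 gives $\mathbb H_{-1}=K_1(B)\oplus F_1$ with $F_1$ free. Killing $F_1$ gives $K_1(B)\oplus F_2$ with $F_2$ free, and so on.

Let $(X,G)$ be the limit, and put $M=H^1(X)$ and $A=A(X,G)$. Then $G\cong G_0$, $\dim X=1$, and $T(A)=T(B)$. By (5.1) and (C3), the natural map $H_j(G_1;Q)\to H_j(G;M)$ is bijective for $j\ge1$. Therefore
$$H_j(G;M)\cong\begin{cases}K_1(B),&j=0,\\ K/\mathbb Zu,&j=1,\\ n\mathbb Z,&j=2,\\ 0,&j\ge3.\end{cases}\tag{8.1}$$

Each extension in the last sequence factors through a product with $(Z,\Gamma)$. So the crossed product at each stage commutes with a unital copy of $\mathcal Z$ in $A$. Hence $A$ is $\mathcal Z$-stable [TW, Theorem 2.2]. By (F1), $A$ is classifiable.

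### Step 4. The K-theory and the pairing

Since $G$ is acyclic, (8.1) shows that the only possible differential in (F3) is $d:H_2(G;M)\to\mathbb Z$. We obtain exact sequences
$$0\to\mathbb Z/\operatorname{im}d\xrightarrow{\,1\mapsto[1_A]\,}K_0(A)\to K/\mathbb Zu\to0,\tag{8.2}$$
$$0\to K_1(B)\to K_1(A)\to\ker d\to0.\tag{8.3}$$

We now construct a map $K\to K_0(A)$. For $p\in\tilde P$ with image $\bar p\in P$, define functions on $X$ by pulling back from $X_1$:
$$\theta_p=\theta_0(1)(\bar p),\qquad h_p=h(p)+\beta_0(\bar p).$$
By (7.1), $\theta_p\circ t-\theta_p=h_p$ mod $\mathbb Z$. So (F4) gives an additive map $p\mapsto b(\theta_p,h_p)\in K_0(C(X)\rtimes\langle t\rangle)$.

This map is $G_0$-equivariant, since $G_0$ commutes with $t$. In $A$ the action of $G_0$ is inner. So the map descends to a homomorphism
$$\bar b:K=\tilde P_{G_0}\longrightarrow K_0(A).$$
It has three properties.

* We have $\bar b(u)=b(0,1)=[1_A]$.
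* It induces $\pm\mathrm{id}$ on the quotient $K/\mathbb Zu$ in (8.2). This follows from the boundary formula in (F4), naturality of (F3) for $\langle t\rangle\subset G$, and the description of $H_1(G_1;Q)$ in the proof of Lemma 7.2(a).
* It preserves the trace pairing. An invariant measure $\nu$ on $X$ projects to $\nu_0\times\mu$ on $X_0\times Z$, and $\beta_0(\bar p)$ has mean zero in $z$. So the trace of $\bar b([p])$ is $\int h(p)\,d\nu_0$. By the choice of $\lambda$, this is the value on $[p]\in K_0(B)$ of the trace corresponding to $\nu_0$.

**Claim.** *The map $d$ is injective with image $n\mathbb Z$.*

For $n=0$ this is immediate from (8.1). Let $n\ge1$. Since $n[1_A]=\bar b(nu)=0$, the image of $d$ contains $n\mathbb Z$. Its domain is infinite cyclic, so $d$ is injective. It remains to show that every value of $d$ is divisible by $n$.

For a continuum $W$ with an amenable $G_1$-action, let $d_W$ be the composite
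$$H_2(G_1;H^1(W))\to H_2(G_1;K^1(W))\xrightarrow{d^2}H_0(G_1;K^0(W))\xrightarrow{\mathrm{rank}}\mathbb Z.$$
It is natural in $W$.

Take $N=N_S\subset P$ and $p_g\in\tilde P$ from Lemma 4.2(3). Restricting characters from $P$ to $N$ in (7.1) gives a factor $W$ of $X_1$, with $H^1(W)=Q_N:=\operatorname{Ind}(N\otimes U)$. The map $H_2(G_1;Q_N)\to H_2(G;M)$ is identified with $H_1(G_0;N)\to H_1(G_0;P)$, so it is onto. Hence $\operatorname{im}d=\operatorname{im}d_W$.

Each $c_m$ is the reduction mod $\mathbb Z$ of a $G_0$-map $a_m:\tilde P\to C(X_0\times Z,\mathbb R)$. Here $a_0=h+\beta_0$ and $a_m=\beta_m$ for $m\ge1$, so $a_m(\mathbf 1)\in\{0,1\}$. We have
$$\sum_{g\in S}(g-1)\frac{a_m(p_g)}n=a_m(\mathbf 1)\in\mathbb Z.$$
Thus $p_g\mapsto a_m(p_g)/n$ mod $\mathbb Z$ respects the defining relation of $N$. It gives equivariant maps $c'_m:X_0\times Z\to\hat N$ with $nc'_m=c_m|_N$.

Let $W'$ be the space defined by (7.1) from $N$ and the $c'_m$. Since $X_0\times Z$ is acyclic, $H^1(W')=Q_N$ as well. The map $(y,\theta)\mapsto(y,n\theta)$ is an equivariant surjection $W'\to W$, and it induces multiplication by $n$ on $Q_N$. Hence $d_W=n\,d_{W'}$, which proves the claim.

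By the claim and (8.3), $K_1(A)\cong K_1(B)$. By the claim, (8.2) and the five lemma, $\bar b:K_0(B)\to K_0(A)$ is an isomorphism. It preserves the unit and the trace pairing. By (F2),
$$B\cong A=C(X)\rtimes_rG.\qquad∎$$
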